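\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
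\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}
\newtheorem{note}{Note}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal vectors in Verma modules]{Maximal vectors in Verma modules over Borcherds--Kac--Moody Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be any symmetrizable Kac--Moody or Borcherds--Kac--Moody Lie algebra. We compute $\dim\Hom_\g(M(\mu),M(\lambda))$ for every pair of Verma modules, and we construct all of these homomorphisms. This extends the theorems of Verma and Bernstein--Gelfand--Gelfand to all weights over such $\g$, and settles for them the problem of maximal vectors left open by Kac and Kazhdan [\emph{Adv.\ Math.} 1979].

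Real reflections reduce the problem to the case where $\beta=\lambda-\mu$ lies in the fundamental cone. If $(\beta,\beta)<0$ there, then at every point of the Kac--Kazhdan hyperplane the maximal vectors form a space of dimension $\sum_k\dim\g_{\beta/k}$. This space is canonically the space of cyclic words of weight $-\beta$ in $U(\n^-)$. The proof rests on a vanishing theorem for $H^\bullet(\n^+,S(\g/\mathfrak b))$.

As an application, suppose that no two distinct imaginary simple roots are orthogonal. We show that every submodule of an integrable parabolic Verma module is then a direct sum of parabolic Verma modules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lie algebras and modules in this paper are complex. Let $A=(A_{ij})_{i,j\in\cI}$ be a real matrix whose diagonal entries are $2$ or non-positive, whose other entries are non-positive, and whose $i$-th row is integral whenever $A_{ii}=2$. We assume that $A$ is \emph{symmetrizable}: $d_iA_{ij}=d_jA_{ji}$ for some $d_i>0$. The nodes in $\cI^+=\{i\mid A_{ii}=2\}$ are \emph{real}, and the others are \emph{imaginary}. We take $\cI$ finite, since a given weight space involves only finitely many nodes.

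Let $\g=\n^-\oplus\h\oplus\n^+$ be the Borcherds--Kac--Moody (BKM) Lie algebra of $A$; see \cite{Bo} and \cite[\S11.13]{Kac}. It is a Kac--Moody algebra when $\cI=\cI^+$. It has generators $e_i,f_i$, linearly independent simple roots $\alpha_i$, coroots $\alpha_i^\vee$, positive roots $\Delta^+$ and Weyl group $W=\langle s_i\mid i\in\cI^+\rangle$. Its invariant form satisfies $(\lambda,\alpha_i)=d_i\lambda(\alpha_i^\vee)$. Put $\mathfrak b=\h\oplus\n^+$ and $Q^+=\sum_i\ZZ_{\ge0}\alpha_i$. We write $\mu\preceq\lambda$ if $\lambda-\mu\in Q^+$, and $\mu\prec\lambda$ if in addition $\mu\neq\lambda$. Fix $\rho\in\h^*$ with $\rho(\alpha_i^\vee)=A_{ii}/2$, and put $w\bullet\lambda=w(\lambda+\rho)-\rho$.

Let $M(\lambda)$ be the Verma module with highest weight vector $v_\lambda$, and $L(\lambda)$ its simple quotient. A weight vector is \emph{maximal} if $\n^+$ kills it. The maximal vectors of weight $\mu$ in $M(\lambda)$ form a space
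\[
\Max(\lambda,\mu)\ \cong\ \Hom_\g\big(M(\mu),M(\lambda)\big).
\]

\begin{problem}\label{P1}
For arbitrary $\lambda,\mu\in\h^*$: a) What is $\dim\Max(\lambda,\mu)$? b) How does one write down the elements of this space?
\end{problem}

Two functions of $\beta\in Q^+$ govern the problem:
\begin{equation}
q_\lambda(\beta):=(\lambda+\rho,\beta)-\tfrac12(\beta,\beta),\qquad\quad N(\beta):=\sum_{k\ge1}\dim\g_{\beta/k}\quad(\beta\ne0).
\end{equation}
By the Casimir operator, $\Max(\lambda,\lambda-\beta)\neq0$ forces the \emph{norm equality} $q_\lambda(\beta)=0$.

\begin{note}[Earlier work]\label{N1}
1) In finite type, Verma and Bernstein--Gelfand--Gelfand showed that the dimension is $0$ or $1$, and decided which; see \cite[Chapters 4, 5]{Hu}. For non-critical weights over Kac--Moody algebras see \cite{KT}. Malikov, Feigin and Fuchs \cite{MFF} constructed the maximal vectors attached to real roots.

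2) Kac and Kazhdan \cite{KK} found all pairs with $\Max(\lambda,\mu)\neq0$. For a non-isotropic root $\beta$ with $q_\lambda(\beta)=0$, their Proposition 4.1 gives
\begin{equation}\label{KKbound}
\dim\Max(\lambda,\lambda-\beta)\ \ge\ N(\beta),
\end{equation}
with equality when their equations have no smaller solution. The exact dimension in general, and the construction of these vectors, remained open.

3) In affine type the imaginary roots are isotropic, and their maximal vectors come from the Feigin--Frenkel centre \cite{FF,Fr}.

4) Pal and Teja \cite{PT} returned to Problem \ref{P1} for imaginary roots of negative norm. They took $2\times2$ matrices with negative entries, and $\lambda$ in their cone $P^\pm=\{\lambda\mid\lambda(\alpha_i^\vee)\in\frac{A_{ii}}2\ZZ_{\ge0}\ \forall i\}$. By direct computation they found equality in \eqref{KKbound} for $\beta=\alpha_1+n\alpha_2$ and $2\alpha_1+2\alpha_2$. Pal, Sarkar and Teja \cite{PST} added $2\alpha_1+n\alpha_2$ and $3\alpha_1+3\alpha_2$.
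\end{note}

Theorems \ref{A}--\ref{C} below solve Problem \ref{P1} for every $\g$ as above and all $\lambda,\mu$. The interest of \cite{PT,PST} in maximal vectors comes from a second problem.

\begin{problem}\label{P2}
Let $\lambda\in P^\pm$. Do maximal vectors give all the relations of $L(\lambda)$, and of the other integrable modules with highest weight $\lambda$? How many relations are needed in each weight?
\end{problem}

Theorem \ref{D} solves this when no two distinct imaginary simple roots are orthogonal. That covers all indecomposable matrices of rank 2, and the matrix of the Monster Lie algebra.

\begin{note}[The method and its sources]
The top term of a maximal vector is an $\n^+$-invariant polynomial, and the main task is to show that every invariant arises in this way. The obstruction lies in a complex that does not depend on $\lambda$, so we may study it at a weight of our choice. At $\lambda=\beta/2-\rho$, the contravariant form has alternating definite signs along the Poincar\'e--Birkhoff--Witt (PBW) filtration, in all weights above $\lambda-\beta$. Kostant's Laplacian formula \cite{Ko,GL} then becomes an identity of K\"ahler type, which kills the obstruction.

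This sign pattern is modelled on the conjecture of Schmid and Vilonen \cite{SV} for reductive groups. Reading off signatures from large $\lambda$ goes back to Wallach \cite{Wa}. In affine type, the cohomology in question is the subject of the strong Macdonald theorems of Fishel--Grojnowski--Teleman \cite{FGT} and Slofstra \cite{Sl2}. They use a K\"ahler metric on the flag variety; see \cite{Sl1} for the difficulties of that method in indefinite type.
\end{note}

\section{Elements in the study of maximal vectors}

Put $U=U(\n^-)$, and identify $U$ with $M(\lambda)$ by $u\mapsto uv_\lambda$. A subscript $\beta$ on $U$, or on a space built from it, denotes the part of weight $-\beta$. Thus $\Max(\lambda,\mu)\subseteq U_{\lambda-\mu}$. The first ingredient is Kac's fundamental cone.

\begin{definition}
Let $\cK$ be the set of non-zero $\beta\in Q^+$ with connected support and with $(\beta,\alpha_i)\le0$ for all $i$.
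\end{definition}

\begin{observation}\label{types}
The inequality $(\beta,\alpha_i)\le0$ is automatic at imaginary nodes. Every $\beta\in\cK$ has one of three types:
\begin{itemize}
\item \emph{negative}: $(\beta,\beta)<0$;
\item \emph{Heisenberg}: $\beta=n\alpha_i$ with $A_{ii}=0$;
\item \emph{affine}: $\beta=n\delta$, where $\supp\beta\subseteq\cI^+$ is an affine diagram with null root $\delta$.
\end{itemize}
Indeed, $(\beta,\beta)=0$ forces $(\beta,\alpha_i)=0$ on $\supp\beta$. An imaginary node of $\supp\beta$ then has $A_{ii}=0$ and no neighbour in $\supp\beta$. If all nodes of $\supp\beta$ are real, use \cite[Theorem 4.3]{Kac}.
\end{observation}

For $\beta\in\cK$ of the first two types put $r(\beta):=N(\beta)$. In the affine type define $r$ by
\[
1+\sum_{n\ge1}r(n\delta)z^n\ =\ \prod_{k\ge1}(1-z^k)^{-\dim\g_{k\delta}}.
\]

\begin{definition}[Symbols]
Let $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ be the PBW filtration of $U$, in which all of $\n^-$ has degree one. The action of $\n^+$ on $M(\lambda)$ preserves it. The induced action on
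\[
S=\bigoplus_kS^k:=\gr U=S(\g/\mathfrak b)
\]
is the natural action by derivations, and does not depend on $\lambda$. Let $\cA=\bigoplus_k\cA^k$ be the ring of $\n^+$-invariants of $S$. Then
\begin{equation}\label{upper}
\gr\Max(\lambda,\lambda-\beta)\subseteq\cA_\beta\qquad\text{for all }\lambda,\beta.
\end{equation}
For $\gamma=\sum c_i\alpha_i\in Q^+$ we write $f^\gamma=\prod f_i^{c_i}\in\cA_\gamma$.
\end{definition}

\begin{definition}[Moves]\label{moves}
Let $\beta=\lambda-\mu\in Q^+$, and let $i$ be a node with $(\beta,\alpha_i)>0$. Then $i$ is real. Put $m=(\lambda+\rho)(\alpha_i^\vee)$ and $n=(\mu+\rho)(\alpha_i^\vee)$, so that $m-n$ is a positive integer. The \emph{move} at $i$ is
\[
(\lambda,\mu)\ \longmapsto\ (\lambda-m'\alpha_i,\ \mu-n\alpha_i),\qquad
m':=\begin{cases}0&\text{if }m,n\in\ZZ\text{ and }n<0<m,\\ m&\text{otherwise.}\end{cases}
\]
So the new pair is $(\lambda,s_i\bullet\mu)$ in the first case, and $(s_i\bullet\lambda,s_i\bullet\mu)$ in the second. In both cases $\beta$ drops by a positive integer multiple of $\alpha_i$.

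A pair admitting no move is \emph{reduced}. Any sequence of moves reaches a reduced pair $(\lambda^\flat,\mu^\flat)$ in at most $\hgt\beta$ steps. We call it a \emph{reduction} of $(\lambda,\mu)$.
\end{definition}

\begin{definition}[Cyclic words]\label{projector}
Put $\Cyc=U/[U,U]$, where $[U,U]$ is the linear span of the commutators. It is spanned by the words in the $f_i$, taken up to rotation. Using the action of $e_i$ on $M(\lambda)$, define
\[
D_\lambda:U_\beta\to U_\beta,\qquad D_\lambda(u)=\sum_{i\in\cI}\big[f_i,\ e_i\cdot u\big].
\]
This operator preserves $F$, and $\gr D_\lambda$ does not depend on $\lambda$. So neither do its non-zero eigenvalues $c_1,\dots,c_l$, listed with multiplicity. We put
\[
\pi_\lambda:=\prod_{j=1}^l\big(1-D_\lambda/c_j\big).
\]
It depends polynomially on $\lambda$.
\end{definition}

\section{Main results}

\subsection{Counting maximal vectors}

\begin{question}[{\cite[Question 2]{PST}}]\label{Q1}
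Can \eqref{KKbound} be strict when $\beta$ is not a minimal solution?
\end{question}

In the fundamental cone, intermediate solutions have no effect at all.

\begin{thmx}\label{A}
Let $\beta\in\cK$, and let $\lambda\in\h^*$ be any weight with $q_\lambda(\beta)=0$.
\begin{itemize}
\item[(a)] $\gr\Max(\lambda,\lambda-\beta)=\cA_\beta$, and this space has dimension $r(\beta)$.
\end{itemize}
If $(\beta,\beta)<0$, so that $r(\beta)=N(\beta)$, then moreover:
\begin{itemize}
\item[(b)] The PBW degrees of the maximal vectors are given by
\[
(1-t^{-1})\sum_k\dim\cA^k_\beta\ t^k\ =\ \text{the coefficient of }e^{-\beta}\text{ in }\prod_{\alpha\in\Delta^+}\Big(\frac{1-e^{-\alpha}}{1-te^{-\alpha}}\Big)^{\dim\g_\alpha}.
\]
\item[(c)] The weight space of weight $\lambda-\beta$ in $H^p(\n^+,M(\lambda))$ has dimension $N(\beta)$ for $p=0,1$, and is zero for $p\ge2$.
\end{itemize}
\end{thmx}

The new case is the negative one. We derive the affine case from the Feigin--Frenkel theorem, and claim no novelty for it. The next theorem answers Problem \ref{P1}a).

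\begin{thmx}\label{B}
Let $\lambda,\mu\in\h^*$ and $\beta=\lambda-\mu$. Let $(\lambda^\flat,\mu^\flat)$ be any reduction of $(\lambda,\mu)$, and put $\beta^\flat=\lambda^\flat-\mu^\flat$. If $\beta^\flat\notin Q^+$, then $\Max(\lambda,\mu)=0$. Otherwise write $\beta^\flat=\beta_1+\dots+\beta_s$, $s\ge0$, according to the connected components of its support. Then each $\beta_j$ lies in $\cK$, and
\[
\dim\Hom_\g\big(M(\mu),M(\lambda)\big)=
\begin{cases}
r(\beta_1)\cdots r(\beta_s)&\text{if }q_{\lambda^\flat}(\beta_j)=0\text{ for all }j,\\
0&\text{otherwise.}
\end{cases}
\]
In the first case, $\gr\Max(\lambda,\mu)=f^{\beta-\beta^\flat}\cA_{\beta^\flat}$.
\end{thmx}

In finite type $\cK$ is empty, and we recover Verma's bound $\dim\le1$. At the other extreme there are no moves.

\begin{cor}\label{imag}
Suppose $\cI^+=\emptyset$, and let $\beta=\sum b_i\alpha_i\in Q^+$ have non-empty connected support. Then $\dim\Max(\lambda,\lambda-\beta)=N(\beta)$ for every $\lambda$ with $q_\lambda(\beta)=0$. If all off-diagonal entries of $A$ are non-zero, then $\n^-$ is free, and by Witt's formula this is the number of necklaces
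\[
\frac1{\hgt\beta}\sum_{k\mid\gcd(b_i)}\varphi(k)\,\frac{(\hgt\beta/k)!}{\prod_i(b_i/k)!}.
\]
\end{cor}

This contains the counts of Note \ref{N1}, 4). So the answer to Question \ref{Q1} is no for the algebras of \cite{PST}. With one real node it becomes yes, even for an imaginary root and $\lambda\in P^\pm$.

\begin{example}
Let $A=\left(\begin{smallmatrix}2&-2\\-2&-2\end{smallmatrix}\right)$, $\lambda(\alpha_1^\vee)=0$, $\lambda(\alpha_2^\vee)=-4$ and $\beta=3\alpha_1+2\alpha_2$. Then $q_\lambda(\beta)=0$, and $N(\beta)=1$ because $s_1\beta=\alpha_1+2\alpha_2$. The move at node $1$ has $m=1$ and $n=-1$. It gives $\lambda^\flat=\lambda$ and $\beta^\flat=2\alpha_1+2\alpha_2$, with $q_\lambda(\beta^\flat)=0$. Hence $\dim\Max(\lambda,\lambda-\beta)=N(\beta^\flat)=2$.
\end{example}

\subsection{Constructing maximal vectors}

We turn to Problem \ref{P1}b). Part (a) below takes the place of Verma's uniqueness theorem.

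\begin{thmx}\label{C}
Let $\lambda,\mu\in\h^*$ with $\beta=\lambda-\mu\in Q^+$.
\begin{itemize}
\item[(a)] The natural map $\Max(\lambda,\mu)\to\Cyc_\beta$ is injective. If $(\lambda,\mu)$ is reduced and $\Max(\lambda,\mu)\ne0$, it is bijective, with inverse $[w]\mapsto\pi_\lambda(w)$.
\item[(b)] Suppose $\Max(\lambda,\mu)\neq0$. Reduce $(\lambda,\mu)$ by moves at $i_1,\dots,i_l$, with exponents $m'_t,n_t$ as in Definition \ref{moves}. Then
\[
[w]\ \longmapsto\ f_{i_1}^{-n_1}\cdots f_{i_l}^{-n_l}\ \pi_{\lambda^\flat}(w)\ f_{i_l}^{m'_l}\cdots f_{i_1}^{m'_1}
\]
is an isomorphism $\Cyc_{\beta^\flat}\to\Max(\lambda,\mu)$. The product is evaluated from the inside by the finite sums $f^{-n}uf^{m}=\sum_j\binom{-n}{j}(\ad f)^j(u)f^{m-n-j}$, and all negative powers cancel.
\item[(c)] Suppose that $\beta\ne0$, $q_\lambda(\beta)=0$, and $q_\lambda(\gamma)\ne0$ for $0\prec\gamma\prec\beta$. Let $f_a\in\g_{-\gamma_a}$ be the orthonormal basis of $\n^-$ from Subsection \ref{notation}. Then $\Max(\lambda,\mu)$ consists of the vectors
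\[
\theta_\tau=\sum_{k\ge1}\ \sum_{\gamma_{a_1}+\dots+\gamma_{a_k}=\beta}\frac{\tau(f_{a_k}\cdots f_{a_1})}{\prod_{j=1}^{k-1}q_\lambda(\gamma_{a_1}+\dots+\gamma_{a_j})}\ f_{a_k}\cdots f_{a_1},\qquad\tau\in\Cyc_\beta^*.
\]
If $\beta\in\cK$, then $\tau\mapsto\theta_\tau$ is injective.
\end{itemize}
\end{thmx}

For $\beta^\flat=0$, part (b) is a product of complex powers as in \cite{MFF}. Part (c) uses the recursion of \cite{ABRR} for the inverse contravariant form, whose residues Mudrov \cite{Mu} used in finite type. As a by-product we find the size of $\Cyc$ and of $\cA$ in every weight.

\begin{cor}\label{cocenter}
Given $\beta\in Q^+$, repeatedly subtract a simple root that pairs positively with it, until none is left. Let $\beta_1,\dots,\beta_s$ be the connected components of the result. Then
\[
\dim\Cyc_\beta=\dim\cA_\beta=r(\beta_1)\cdots r(\beta_s).
\]
In particular, $\dim\Cyc_\beta=\sum_k\dim\g_{\beta/k}$ for every $\beta\in\cK$ of negative norm.
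\end{cor}

\subsection{Submodules and presentations of integrable modules}

Here we assume:
\begin{equation}\label{J}
A_{ij}\neq0\ \text{ for all distinct imaginary nodes }i,j.
\end{equation}
Write $\g=\fu^-\oplus\fl\oplus\fu^+$, where $\fl$ is generated by $\h$ and the real $e_i,f_i$. Let $P^{\rm re}$ be the set of $\lambda$ with $\lambda(\alpha_i^\vee)\in\ZZ_{\ge0}$ for all $i\in\cI^+$. It contains $P^\pm$. For $\lambda\in P^{\rm re}$, let $V(\lambda)$ be the simple $\fl$-module of highest weight $\lambda$, and let $\overline M(\lambda)=U(\g)\otimes_{U(\fl\oplus\fu^+)}V(\lambda)$ be the parabolic Verma module.

Jurisich \cite{Ju} proved that under \eqref{J}, $\fu^-$ is the free Lie algebra on $V=\bigoplus_{j\notin\cI^+}V(-\alpha_j)$. Put $\Cyc(V)=\CC\oplus\bigoplus_{k\ge1}(V^{\otimes k})_{\ZZ/k}$. For $\lambda,\mu\in P^{\rm re}$ define
\[
n_{\lambda\mu}:=\begin{cases}\big[V(\lambda)\otimes\Cyc(V):V(\mu)\big]&\text{if }\mu\preceq\lambda\text{ and }q_\lambda(\lambda-\mu)=0,\\0&\text{otherwise.}\end{cases}
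\]

\begin{thmx}\label{D}
Assume \eqref{J}, and let $\lambda,\mu\in P^{\rm re}$.
\begin{itemize}
\item[(a)] $\dim\Hom_\g(\overline M(\mu),\overline M(\lambda))=n_{\lambda\mu}$.
\item[(b)] Every submodule of $\overline M(\lambda)$ is a direct sum of modules $\overline M(\nu)$.
\item[(c)] There is an exact sequence $0\to\bigoplus_{\nu\prec\lambda}\overline M(\nu)^{\oplus E_{\lambda\nu}}\to\overline M(\lambda)\to L(\lambda)\to0$, where
\[
E_{\lambda\nu}=\sum_{k\ge1}(-1)^{k-1}\sum_{\lambda=\mu_0\succ\mu_1\succ\dots\succ\mu_k=\nu}n_{\mu_0\mu_1}\cdots n_{\mu_{k-1}\mu_k}.
\]
\end{itemize}
\end{thmx}

In particular $\ch L(\lambda)=\ch\overline M(\lambda)-\sum_\nu E_{\lambda\nu}\ch\overline M(\nu)$. Under \eqref{J}, this is a formula of the kind requested in \cite[Question 3]{PT}. Rank-2 cases with one interior solution of the norm equality are treated in \cite{PST}, up to an undetermined dimension that Corollary \ref{imag} supplies.

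\begin{example}
Let $A=\left(\begin{smallmatrix}-4&-1\\-1&-4\end{smallmatrix}\right)$, $\lambda(\alpha_1^\vee)=-6$ and $\lambda(\alpha_2^\vee)=0$. The non-zero solutions of the norm equality are $4\alpha_1$, $\alpha_2$, $\alpha_1+2\alpha_2$ and $2\alpha_1+2\alpha_2$. Part (c) gives $E=1,1,0,1$ respectively. The last relation can be checked by hand: the vector
\[
\big(8f_1f_2^2f_1-8f_2f_1f_2f_1+f_2^2f_1^2\big)v_\lambda
\]
is non-zero and maximal in $M(\lambda)/Uf_2v_\lambda$. The corresponding term is missing from Case (C) of \cite[Theorem C(III)]{PT}.
\end{example}

\subsection{Organization of the paper}
Section \ref{S4} proves the Laplacian formula and the sign property of the contravariant form. Section \ref{S5} contains the vanishing theorem and proves Theorem \ref{A}. Sections \ref{S6}, \ref{S7} and \ref{S8} prove Theorems \ref{B}, \ref{C} and \ref{D}.

\section{Preliminaries on the contravariant form}\label{S4}

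\subsection{Notations}\label{notation}
1) For $\gamma\in\h^*$, define $h_\gamma\in\h$ by $\nu(h_\gamma)=(\nu,\gamma)$. Rescale the generators so that $(e_i,f_i)=1$. Then $[e_i,f_i]=h_i:=h_{\alpha_i}$.

2) Let $\sigma$ be the anti-involution of $\g$ that fixes $\h$ and exchanges $e_i$ and $f_i$. The symmetric form $\langle x,y\rangle=(\sigma x,y)$ satisfies $\langle[z,x],y\rangle=\langle x,[\sigma z,y]\rangle$. It is \emph{positive definite} on the real Lie algebra generated by the $f_i$; see \cite[\S2]{Bo} or \cite[Theorem 11.7 and \S11.13]{Kac}.

3) Fix a real orthonormal basis of root vectors $f_a\in\g_{-\gamma_a}$ of $\n^-$ that contains the $f_i$. Put $e_a=\sigma f_a$ and $[f_a,f_b]=\sum_cc_{ab}^cf_c$. The $\h$-component of $[e_a,f_b]$ is $\delta_{ab}h_{\gamma_a}$.

4) We also write $\langle\cdot,\cdot\rangle$ for the contravariant form on $M(\lambda)$. It is symmetric, $\langle v_\lambda,v_\lambda\rangle=1$, and $e_a$ is adjoint to $f_a$. Call $\lambda$ \emph{real} if all $(\lambda,\alpha_i)$ are real. For real $\lambda$ everything is defined over $\mathbb R$, and statements about signs refer to the real points.

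\subsection{The Laplacian}
The invariant form identifies $\n^-$ with the graded dual of $\n^+$. So $C^p=\bigwedge^p\n^-\otimes M(\lambda)$ is the cochain complex of $\n^+$ with coefficients in $M(\lambda)$, weight by weight. Let $C_\beta$ be its part of weight $\lambda-\beta$, which is finite-dimensional.

Let $\eps(y)$ be exterior multiplication by $y\in\n^-$. Put $\eps_a=\eps(f_a)$, and let $\iota_a$ be the adjoint contraction. The differential and its adjoint for $\langle\cdot,\cdot\rangle$ are
\[
d=\sum_a\eps_ae_a+\frac12\sum_{a,b,c}c_{ab}^c\,\eps_a\eps_b\iota_c,\qquad
\partial=\sum_a\iota_af_a+\frac12\sum_{a,b,c}c_{ab}^c\,\eps_c\iota_b\iota_a.
\]
The following is Kostant's formula. We include a proof, since we need it for all BKM algebras and all $\lambda$.

\begin{lemma}\label{Kostant}
On $C_\beta$ we have $d\partial+\partial d=q_\lambda(\beta)$. In particular,
\begin{equation}\label{Casimir}
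\sum_af_ae_a\,u=q_\lambda(\beta)\,u\qquad\text{for }u\in M(\lambda)\text{ of weight }\lambda-\beta.
\end{equation}
\end{lemma}

\begin{proof}
Brackets of operators are supercommutators. Put $\square=[d,\partial]$. The operator $\theta(y)=[\partial,\eps(y)]$ is the diagonal action of $y\in\n^-$ on $C$. For a simple root we have $c_{ab}^i=0$, so $[d,\eps_i]=0$ and $[\square,\eps_i]=[d,\theta(f_i)]$. We compute this bracket for the two sums $d'$ and $d''$ in $d$.

By invariance, $[e_a,f_i]=\delta_{ai}h_i+\sum_bc_{ib}^ae_b$. Hence
\[
[d',\theta(f_i)]=\sum_a\eps_a[e_a,f_i]-\sum_b\eps([f_i,f_b])e_b=\eps_i\otimes h_i.
\]
Next, $d''$ is the odd derivation of $\bigwedge\n^-$ with $\langle d''y,f_a\wedge f_b\rangle=\langle y,[f_a,f_b]\rangle$ for $y\in\n^-$. Thus
\[
\big\langle d''[f_i,y],\,f_a\wedge f_b\big\rangle=\big\langle y,\ [[e_i,f_a],f_b]+[f_a,[e_i,f_b]]\big\rangle.
\]
The number $\langle(\ad f_i)d''y,f_a\wedge f_b\rangle$ is the same expression with the $\h$-components of $[e_i,f_a]$ and $[e_i,f_b]$ omitted. The difference is $\langle f_i\wedge[h_i,y],f_a\wedge f_b\rangle$. So the odd derivations $[d'',\ad f_i]$ and $\eps_i\ad h_i$ are equal.

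Altogether, on $C_\gamma$,
\[
[\square,\eps_i]=(\lambda-\gamma,\alpha_i)\,\eps_i=\big(q_\lambda(\gamma+\alpha_i)-q_\lambda(\gamma)\big)\eps_i.
\]
Let $\mathbf q$ act on $C_\gamma$ by $q_\lambda(\gamma)$. Then $\square-\mathbf q$ commutes with all $\eps_i$ and with $\partial$, hence with all $\theta(f_i)$. Since $[\theta(f_i),\eps(y)]=\eps([f_i,y])$, it commutes with all $\eps(y)$. These operators generate $C$ from $1\otimes v_\lambda$, which $\square-\mathbf q$ kills.
\end{proof}

\subsection{Signs along the PBW filtration}
Let $U^k_\gamma$ be the orthogonal complement of $F_{k-1}U_\gamma$ in $F_kU_\gamma$, for the contravariant form of $M(\lambda)$.

\begin{prop}\label{signs}
Let $\lambda$ be real and $\gamma\in Q^+$. Suppose $q_\lambda(\gamma')<0$ whenever $0\prec\gamma'\preceq\gamma$. Then for every $k$, the contravariant form is non-degenerate on $F_kU_\gamma$, and $(-1)^k\langle\cdot,\cdot\rangle$ is positive definite on $U^k_\gamma$.
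\end{prop}

\begin{proof}
We use induction on $\hgt\gamma$, for all $\lambda$ at once. The case $\gamma=0$ is clear, so let $\gamma\neq0$.

\smallskip\noindent\underline{Step 1}. \emph{Non-degeneracy.}
Let $u\in F_kU_\gamma$ be orthogonal to $F_kU_\gamma$. Each $e_au$ lies in $F_k$. It is orthogonal to $F_{k-1}$, because $f_aF_{k-1}\subseteq F_k$. So $e_au\in U^k_{\gamma-\gamma_a}$. By \eqref{Casimir},
\[
\sum_a\langle e_au,e_au\rangle=q_\lambda(\gamma)\langle u,u\rangle=0.
\]
By induction, the form is definite of the same sign on all the spaces $U^k_{\gamma-\gamma_a}$. Hence every $e_au$ is zero. Now \eqref{Casimir} gives $q_\lambda(\gamma)u=0$, so $u=0$.

\smallskip\noindent\underline{Step 2}. \emph{Signs.}
Choose $\eta$ with $(\eta,\alpha_i)=1$ for all $i$. The hypothesis holds for $\lambda-T\eta$ for all $T\ge0$. By Step 1, the signature of $F_kU_\gamma$ does not depend on $T$, so we may let $T\to\infty$.

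For $u\in F_k$, we have $[e_a,u]\in F_k+F_{k-1}\mathfrak b$ in $U(\g)$. Its symbol in $S^k(\g)$ is $\sum_b[e_a,f_b]\,\partial\bar u/\partial f_b$, where $\bar u\in S^k$ is the image of $u$. So $e_a$ acts on $U=M(\lambda-T\eta)$ as $e_a^0-TL_a$, with $e_a^0$ and $L_a$ independent of $T$. Here $e_a^0$ preserves $F$, while $L_a$ lowers $F$ by one and has symbol $\hgt(\gamma_a)\,\partial/\partial f_a$.

Take the ordered PBW monomials $f^{\mathbf n}=\prod f_a^{n_a}$, and rescale them to $T^{-|\mathbf n|/2}f^{\mathbf n}$. In this basis the matrix of $T^{-1/2}e_a$ tends to the matrix of $-\hgt(\gamma_a)\,\partial/\partial f_a$ on monomials. So the Gram matrix tends to the diagonal matrix with entries
\[
(-1)^{|\mathbf n|}\prod_an_a!\,\hgt(\gamma_a)^{n_a}.
\]
Hence $F_kU_\gamma$ has signature $\sum_{j\le k}(-1)^j\dim S^j_\gamma$. By subtraction, $U^k_\gamma$ has signature $(-1)^k\dim U^k_\gamma$.
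\end{proof}

The next lemma supplies a weight to which this applies. It is Kac's inequality for the fundamental cone \cite{Kac80}.

\begin{lemma}\label{cone}
Let $\beta\in\cK$ have negative norm, and put $\lambda_0=\beta/2-\rho$. Then $q_{\lambda_0}(\beta)=0$, and $q_{\lambda_0}(\gamma)<0$ for $0\prec\gamma\prec\beta$.
\end{lemma}

\begin{proof}
Write $\beta=\sum b_i\alpha_i$ and $\gamma=\sum x_ib_i\alpha_i$, with $i\in\supp\beta$ and $0\le x_i\le1$. Then
\[
2q_{\lambda_0}(\gamma)=(\gamma,\beta-\gamma)=\sum_ix_i(1-x_i)\,b_i(\alpha_i,\beta)+\frac12\sum_{i\ne j}(x_i-x_j)^2\,b_ib_j(\alpha_i,\alpha_j).
\]
No term on the right is positive. Suppose the sum vanishes and $0\prec\gamma\prec\beta$. By connectedness all $x_i$ are equal, and they lie strictly between $0$ and $1$. Then $(\alpha_i,\beta)=0$ on $\supp\beta$, which contradicts $(\beta,\beta)<0$.
\end{proof}

\section{Theorem \ref{A}: Maximal vectors in the fundamental cone}\label{S5}

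\subsection{The vanishing theorem}
Filter $C$ by $F_kC=\bigwedge\n^-\otimes F_k$. The associated graded space is $\bar C^{p,k}=\bigwedge^p\n^-\otimes S^k$.

The operator $d$ preserves $F$. It induces the differential $\bar d$ that computes $H^\bullet(\n^+,S)$. The operator $\partial$ raises $F$ by one. It induces the Koszul differential
\[
\kappa=\sum_a\iota_af_a:\ \bar C^{p,k}\to\bar C^{p-1,k+1},
\]
which is exact in every non-zero weight. Neither $\bar d$ nor $\kappa$ depends on $\lambda$. The top-degree part of Lemma \ref{Kostant} reads $\bar d\kappa+\kappa\bar d=0$.

\begin{prop}\label{vanishing}
Let $\beta\in\cK$ have negative norm.
\begin{itemize}
\item[(a)] $H^p(\n^+,S)_\beta=0$ for $p\ge2$.
\item[(b)] $\kappa$ induces isomorphisms $H^1(\n^+,S^{k-1})_\beta\to\cA^k_\beta$. In particular, an element of $\bar C^1_\beta$ killed by both $\bar d$ and $\kappa$ lies in the image of $\bar d$.
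\end{itemize}
\end{prop}

\begin{proof}
(a) Take $\lambda=\lambda_0$ from Lemma \ref{cone}, and work over $\mathbb R$. For $p\ge1$, the space $C^p_\beta$ involves only those $U_\gamma$ with $\gamma\prec\beta$. Proposition \ref{signs} therefore gives an orthogonal decomposition
\[
C^p_\beta=\bigoplus_kC^{p,k},\qquad C^{p,k}=\bigoplus_{\gamma\prec\beta}\big({\textstyle\bigwedge^p}\n^-\big)_{\beta-\gamma}\otimes U^k_\gamma\ \cong\ \bar C^{p,k}_\beta\qquad(p\ge1).
\]
It splits $F$. Multiplying the form by $(-1)^k$ on $C^{p,k}$ gives a positive definite form. Let $*$ denote adjoints for this new form.

Let $x\in C^{p,k}$ with $p\geq 1$. Then $dx\in F_k$, and $\langle dx,F_{k-2}\rangle=\langle x,\partial F_{k-2}\rangle=0$. So $d=d_0+d_{-1}$, where the subscript is the change in $k$. As $\partial$ is adjoint to $d$ for the original form, on $C^{p+1}_\beta$ we get
\[
\partial=\partial_0+\partial_1,\qquad\partial_0=d_0^*,\qquad d_{-1}=-\partial_1^*.
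\]
Under $C^{p,k}\cong\bar C^{p,k}_\beta$, the operator $d_0$ becomes $\bar d$ and $\partial_1$ becomes $\kappa$.

Now let $p\ge2$. By Lemmas \ref{Kostant} and \ref{cone}, $d\partial+\partial d=0$ on $C^p_\beta$. The component of this identity that preserves $k$ is
\[
\bar d\,\bar d^*+\bar d^*\bar d\ =\ \kappa\kappa^*+\kappa^*\kappa.
\]
The kernel of the left side is isomorphic to $H^p(\n^+,S)_\beta$. The right side is invertible, because $\kappa$ is exact.

(b) We argue as for Connes' exact sequence in cyclic homology. Let $Z^p$ be the kernel of $\kappa$ on $\bar C^p_\beta$. Then $(Z,\bar d)$ is a complex, with $Z^0=S_\beta$ and $H^0(Z)=\cA_\beta$. The exact sequences $0\to Z^p\to\bar C^p_\beta\xrightarrow{\kappa}Z^{p-1}\to0$ give a long exact sequence
\[
\cdots\to H^p(Z)\to H^p(\n^+,S)_\beta\xrightarrow{\ \kappa\ }H^{p-1}(Z)\to H^{p+1}(Z)\to\cdots.
\]
By (a), $H^{p-1}(Z)$ embeds in $H^{p+1}(Z)$ for all $p\ge2$. Since $Z$ is bounded, $H^p(Z)=0$ for all $p\ge1$. The sequence at $p=1$ now gives (b).
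\end{proof}

\subsection{Negative norm}
We return to arbitrary complex weights.

\begin{lemma}\label{lift}
Let $\beta\in\cK$ have negative norm, and let $q_\lambda(\beta)=0$. If $y\in F_kC^1_\beta$ satisfies $dy=0$ and $\partial y=0$, then $y=du$ for some $u\in F_kU_\beta$.
\end{lemma}

\begin{proof}
Use induction on $k$, starting from $F_{-1}=0$. The image of $y$ in $\bar C^{1,k}_\beta$ is killed by $\bar d$ and $\kappa$. By Proposition \ref{vanishing}(b), there is $u\in F_kU_\beta$ with $y-du\in F_{k-1}C^1_\beta$. This element is killed by $d$. It is also killed by $\partial$, since $\partial du=q_\lambda(\beta)u=0$. So the induction hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} for $(\beta,\beta)<0$]
Let $\bar u\in\cA^k_\beta$, and lift it to $u\in F_kU_\beta$. Then $du$ lies in $F_{k-1}C^1_\beta$ and is killed by $d$ and $\partial$. By Lemma \ref{lift}, $du=du'$ for some $u'\in F_{k-1}U_\beta$. So $u-u'$ is a maximal vector with symbol $\bar u$. Thus \eqref{upper} is an equality.

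The right side of (b) equals $\sum_{p,k}(-1)^pt^k\dim\bar C^{p,k}_\beta$. We may compute this Euler characteristic from the cohomology of $\bar d$, and Proposition \ref{vanishing} gives the left side.

Differentiate (b) at $t=1$. The left side gives $\dim\cA_\beta$. The product on the right equals $1$ at $t=1$, and its derivative there is
\[
\sum_{\alpha\in\Delta^+}\dim\g_\alpha\,\frac{e^{-\alpha}}{1-e^{-\alpha}}.
\]
The coefficient of $e^{-\beta}$ in this series is $N(\beta)$. This proves (a).

Finally, $C_\beta$ is a finite filtered complex whose associated graded complex is exact in degrees $p\ge2$. So $C_\beta$ is exact there too. Its Euler characteristic is $0$, by the case $t=1$ above. Hence $H^1$ and $H^0$ have the same dimension, which proves (c).
\end{proof}

\subsection{Norm zero}
Let $\beta=n\alpha_i$ be of Heisenberg type. Then $e_i\cdot f_i^n=q_\lambda(\beta)f_i^{n-1}$, $\cA_\beta=\CC f_i^n$ and $N(\beta)=1$. So Theorem \ref{A}(a) is clear.

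\begin{proof}[Proof of Theorem \ref{A}(a) for $\beta=n\delta$ of affine type]
This is the standard argument, cf.\ \cite{Fr,Sl2}. We give it in a form that covers the twisted types. Only the nodes of $\supp\delta$ matter, so let $\g$ be affine.

By \cite[Theorems 7.4 and 8.3]{Kac}, $[\g,\g]$ is a central extension of $\bigoplus_{k\in\ZZ}\fs_kz^k$. Here $\fs=\mathfrak m^-\oplus\mathfrak t\oplus\mathfrak m$ is a finite-dimensional simple Lie algebra with a diagram automorphism $\omega$ of order $o\le3$, and the subscript $k$ denotes the eigenspace of $\omega$ for $\exp(2\pi\sqrt{-1}\,k/o)$. Moreover,
\[
\n^+=\mathfrak m_0\oplus\bigoplus_{k>0}\fs_kz^k,\qquad\g_{k\delta}=\mathfrak t_kz^k.
\]
View $S$ as polynomial functions on $\n^+$. Elements of $S_{n\delta}$ are $\mathfrak t_0$-invariant and depend only on $X(z)\in\n^+$ modulo $z^{n+1}$. We work modulo $z^{n+1}$.

\smallskip\noindent\underline{Step 1}. \emph{Upper bound.}
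Let $(E,H,E^-)$ be the $\omega$-fixed principal $\mathfrak{sl}_2$-triple with $E$ the sum of the Chevalley generators of $\mathfrak m$. Let $\mathfrak c$ be the centralizer of $E^-$. Then $\fs=[\fs,E]\oplus\mathfrak c$ and $[\mathfrak t\oplus\mathfrak m,E]=\mathfrak m$. Each $\fs_k$ is a sum of odd-dimensional simple $\mathfrak{sl}_2$-modules, so $\dim\mathfrak c_k=\dim\mathfrak t_k$.

Put $\Sigma=E+\bigoplus_{k>0}\mathfrak c_kz^k$. The part $\CC[\Sigma]_n$ of weight $n$ in $z$ has dimension $r(n\delta)$. We have
\[
\n^+=[\mathfrak t_0\oplus\n^+,E]+\bigoplus_{k>0}\mathfrak c_kz^k.
\]
So the translates of $\Sigma$, under the connected group with Lie algebra $\mathfrak t_0\oplus\n^+$, are dense. Hence restriction $\cA_{n\delta}\to\CC[\Sigma]_n$ is injective.

\smallskip\noindent\underline{Step 2}. \emph{Lower bound.}
Let $I_1,\dots,I_\ell$ be homogeneous generators of $S(\fs)^{\fs}$, and let $\mathbb V$ be the vacuum vertex algebra of $\fs$ at the critical level. The Feigin--Frenkel theorem \cite{FF,Fr} gives central elements $\hat I_j\in\mathbb V$ whose PBW symbols are the $I_j$ in the variables $\fs z^{-1}$.

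The Verma $\g$-modules of the corresponding level are $\omega$-twisted $\mathbb V$-modules \cite{Li}. By the twisted commutator formula, the modes of $\hat I_j$ commute with $[\g,\g]$. So they send $v_\lambda$ to vectors killed by $\n^+$. The twisted field of a PBW monomial is the normally ordered product of the corresponding derivatives of currents, up to terms with fewer factors. So in degree $\deg I_j$, these vectors have the symbols
\[
I_{j,k}:\ X(z)\longmapsto\text{the coefficient of }z^k\text{ in }I_j(X(z)),\qquad I_{j,k}\in S_{k\delta}.
\]
Symbols multiply when homomorphisms of Verma modules are composed. Hence all polynomials of weight $n$ in the $I_{j,k}$ lie in $\gr\Max(\lambda,\lambda-n\delta)$.

By Kostant's theorem \cite{Ko63}, $(I_1,\dots,I_\ell):E+\mathfrak c\to\CC^\ell$ is an isomorphism, and it sends $E$ to $0$. So the $I_{j,k}$ with $k>0$ generate $\CC[\Sigma]$. Thus the composite of the injections
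\[
\gr\Max(\lambda,\lambda-n\delta)\subseteq\cA_{n\delta}\hookrightarrow\CC[\Sigma]_n
\]
is onto. Since maximal vectors exist, \eqref{Casimir} shows that the level in question is the one with $q_\lambda(n\delta)=n(\lambda+\rho,\delta)=0$.
\end{proof}

\section{Theorem \ref{B}: Reduction by real reflections}\label{S6}

We use the complex powers of \cite{MFF}, in the form given by Mathieu \cite[\S4]{Ma}. Fix $i\in\cI^+$ and put $f=f_i$, $h=\alpha_i^\vee$. Let $e$ be the multiple of $e_i$ with $[e,f]=h$.

Since $\ad f$ is locally nilpotent, we can invert $f$ in $U$ and in $U(\g)$, obtaining $U_f\subset U(\g)_f$. The formula
\[
\phi_c(x)=\sum_{j\ge0}\binom cj(\ad f)^j(x)\,f^{-j}\qquad(c\in\CC)
\]
defines a one-parameter group of automorphisms of both algebras. For $c\in\ZZ$ it is $x\mapsto f^cxf^{-c}$. When $n-m\in\ZZ$, we put $f^nuf^{-m}:=\phi_n(u)f^{n-m}=\phi_m(f^{n-m}u)$.

Let $J_\lambda$ be the left ideal of $U(\g)_f$ generated by the $e_j$ and the $x-\lambda(x)$, $x\in\h$. Then $U(\g)_f/J_\lambda=U_fv_\lambda$ contains $M(\lambda)$. For $\lambda-\mu$ in the root lattice, let $\Max_f(\lambda,\mu)\subset U_f$ be the space of maximal vectors of weight $\mu$ in this module. Thus $u\in\Max_f(\lambda,\mu)$ if and only if $J_\mu u\subseteq J_\lambda$. As before, put $m=\lambda(h)+1$ and $n=\mu(h)+1$.

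\begin{lemma}\label{reflect}
\begin{itemize}
\item[(a)] $u\mapsto f^nuf^{-m}$ is a bijection $\Max_f(\lambda,\mu)\to\Max_f(s_i\bullet\lambda,s_i\bullet\mu)$.
\item[(b)] If $n\in\ZZ$, then $u\mapsto f^nu$ is a bijection $\Max_f(\lambda,\mu)\to\Max_f(\lambda,s_i\bullet\mu)$.
\item[(c)] $\Max_f(\lambda,\mu)=\Max(\lambda,\mu)$, unless $m,n\in\ZZ$ and $m<0<n$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j\ne i$ and $x\in\h$ we have
\[
\phi_{-c}(e_j)=e_j,\qquad\phi_{-c}(x)=x-c\,\alpha_i(x),\qquad\phi_{-c}(e)=e+cf^{-1}(h+1-c).
\]
Indeed, these identities are polynomial in $c$ and hold for integers. Taking $c=m$ gives $\phi_m(J_\lambda)=J_{s_i\bullet\lambda}$. Likewise $\phi_n(J_\mu)=J_{s_i\bullet\mu}$.

Suppose $J_\mu u\subseteq J_\lambda$. Then
\[
J_{s_i\bullet\mu}\,\phi_m(f^{n-m}u)=\phi_m(f^{n-m}J_\mu u)\subseteq J_{s_i\bullet\lambda}.
\]
If $n\in\ZZ$, also $J_{s_i\bullet\mu}f^nu=f^nJ_\mu u\subseteq J_\lambda$. So the maps in (a) and (b) are well defined. The same maps for the new pairs are their inverses.

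For (c), let $\fu_i$ be the sum of the root spaces of $\n^-$ other than $\CC f$. It is stable under $\ad e$ and $\ad f$, and $U_f=\bigoplus_{j\in\ZZ}U(\fu_i)f^j$. Let
\[
w=\sum_{j\ge-k}u_jf^jv_\lambda,\qquad u_j\in U(\fu_i),\quad u_{-k}\neq0,\quad k\ge1,
\]
be a maximal vector of weight $\mu$ outside $M(\lambda)$. We have $ef^jv_\lambda=j(m-j)f^{j-1}v_\lambda$. So the coefficient of $f^{-k-1}v_\lambda$ in $ew$ is $-k(m+k)u_{-k}$, and therefore $m=-k$.

Next let $l\ge1$ be minimal with $f^lw\in M(\lambda)$. Then $ef^lw=l(n-l)f^{l-1}w$ lies in $M(\lambda)$, while $f^{l-1}w$ does not. Therefore $n=l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
\underline{Step 1}. \emph{One move.}
Let $(\lambda,\mu)\mapsto(\lambda',\mu')$ be a move at $i$. Neither pair is exceptional for Lemma \ref{reflect}(c):
\begin{itemize}
\item The old pair has $m-n>0$.
\item In the first case of Definition \ref{moves}, the new pair has parameters $(m,-n)$ with $m>0$.
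\item In the second case it has parameters $(-m,-n)$. These are exceptional only if $m,n\in\ZZ$ and $n<0<m$, which is the first case.
\end{itemize}
So by Lemma \ref{reflect}, the map
\begin{equation}\label{onemove}
\Max(\lambda',\mu')\longrightarrow\Max(\lambda,\mu),\qquad u\longmapsto f^{-n}uf^{m'},
\end{equation}
is bijective. Extend $F$ to $U_f$ by giving $f^{-1}$ degree $-1$. Each $\phi_c$ induces the identity on $\gr U_f=S[f^{-1}]$. So on symbols, \eqref{onemove} is multiplication by $f^{m'-n}$. Iterating, we get
\[
\gr\Max(\lambda,\mu)=f^{\beta-\beta^\flat}\gr\Max(\lambda^\flat,\mu^\flat).
\]

\smallskip\noindent\underline{Step 2}. \emph{Reduced pairs.}
If $\beta^\flat\notin Q^+$, then $U_{\beta^\flat}=0$. Otherwise $(\beta^\flat,\alpha_i)\le0$ for all $i$. For $i\in\supp\beta_j$ we have $(\beta_j,\alpha_i)=(\beta^\flat,\alpha_i)$, so $\beta_j\in\cK$.

Generators from different components commute. Hence $U_{\beta^\flat}=U_{\beta_1}\otimes\dots\otimes U_{\beta_s}$, and for $i\in\supp\beta_j$ the operator $e_i$ acts on the $j$-th factor alone. Therefore
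\begin{equation}\label{product}
\Max(\lambda^\flat,\mu^\flat)=\bigotimes_j\Max(\lambda^\flat,\lambda^\flat-\beta_j),\qquad\cA_{\beta^\flat}=\bigotimes_j\cA_{\beta_j}.
\end{equation}
If $q_{\lambda^\flat}(\beta_j)\ne0$, the $j$-th space of maximal vectors is zero by \eqref{Casimir}. Otherwise Theorem \ref{A}(a) describes it.
\end{proof}

\section{Theorem \ref{C}: Maximal vectors from cyclic words}\label{S7}

\begin{lemma}\label{split}
For all $\lambda$ and $\beta$ we have $U_\beta=\ker D_\lambda\oplus[U,U]_\beta$, and $\pi_\lambda$ is the projection onto the first summand. Moreover $\dim\Cyc_\beta=\dim\cA_\beta$.
\end{lemma}

\begin{proof}
Extend the positive definite form on the real points of $\n^-$ to $S$ in the usual way. The action $\bar e_i$ of $e_i$ on $S$ is then adjoint to the derivation $\ad f_i$. So $\bar D:=\gr D_\lambda=\sum_i\bar e_i^*\bar e_i$ is symmetric and positive semidefinite, with
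\[
\ker\bar D=\cA,\qquad\im\bar D=\cA^\perp=\sum_i(\ad f_i)(S).
\]
As the $f_i$ generate $U$, we have $[U,U]=\sum_i[f_i,U]$. Symmetrization $S\to U$ is a filtered isomorphism that commutes with each $\ad f_i$. Hence $\gr[U,U]=\im\bar D$, which gives the last assertion.

The operator $D_\lambda$ maps $U_\beta$ into $[U,U]_\beta$. Its restriction to $[U,U]_\beta$ has associated graded operator $\bar D|_{\im\bar D}$. So this restriction is invertible, with eigenvalues $c_1,\dots,c_l$. This gives the decomposition. Finally, $\pi_\lambda$ is the identity on $\ker D_\lambda$, and it kills $[U,U]_\beta$ by the Cayley--Hamilton theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
(a) Clearly $\Max(\lambda,\mu)\subseteq\ker D_\lambda$, and $\ker D_\lambda\cong\Cyc_\beta$ by Lemma \ref{split}. For a reduced pair with $\Max(\lambda,\mu)\neq0$, Theorem \ref{B} gives $\dim\Max(\lambda,\mu)=\dim\cA_\beta$. So in that case $\Max(\lambda,\mu)=\ker D_\lambda$.

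(b) Combine (a) with the bijections \eqref{onemove}.

(c) For the moment, let $\lambda$ vary in the open set where $q_\lambda(\gamma)\ne0$ for $0\prec\gamma\prec\beta$. Define symmetric tensors in $U_\gamma\otimes U_\gamma$ by $G_0=1\otimes1$ and
\[
\Theta_\gamma=\sum_a(f_a\otimes f_a)\,G_{\gamma-\gamma_a}\quad(0\prec\gamma\preceq\beta),\qquad G_\gamma=\Theta_\gamma/q_\lambda(\gamma)\quad(0\prec\gamma\prec\beta).
\]
Regard them as maps $U_\gamma^*\to U_\gamma$. Then $\theta_\tau=\Theta_\beta(\tau)$.

Let $B_\gamma:U_\gamma\to U_\gamma^*$ be the contravariant form. By induction and \eqref{Casimir},
\[
\Theta_\gamma B_\gamma=\sum_af_a\,G_{\gamma-\gamma_a}B_{\gamma-\gamma_a}\,e_a=\sum_af_ae_a=q_\lambda(\gamma).
\]
So $B_\gamma$ is invertible for $\gamma\prec\beta$, and consequently $\ker B_\beta=\Max(\lambda,\lambda-\beta)$.

Now let $q_\lambda(\beta)=0$. Transposing the last identity gives $B_\beta\Theta_\beta=0$. Differentiating it in a direction transversal to the hyperplane gives $\Theta_\beta'B_\beta+\Theta_\beta B_\beta'=c$, with a scalar $c\ne0$. Together these show that $\im\Theta_\beta=\ker B_\beta$.

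As $\Theta_\beta$ is symmetric, it factors through an isomorphism $\Max(\lambda,\mu)^*\to\Max(\lambda,\mu)$. By (a), restriction $\Cyc_\beta^*\to\Max(\lambda,\mu)^*$ is onto. For $\beta\in\cK$ it is bijective, by Theorem \ref{A}(a) and Lemma \ref{split}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cocenter}]
By Lemma \ref{split}, Theorem \ref{A}(a) and \eqref{product}, it suffices to show that $\cA_\beta=f_i\cA_{\beta-\alpha_i}$ when $(\beta,\alpha_i)>0$. On $S/f_iS=S(\fu_i)$, the element $e_i$ acts as part of a locally finite representation of $\mathfrak{sl}_2$. It is therefore injective in weight $-\beta$. So every element of $\cA_\beta$ is divisible by $f_i$. The quotient is invariant, because $f_i$ is invariant and $S$ is a domain.
\end{proof}

\section{Theorem \ref{D}: Submodules of parabolic Verma modules}\label{S8}

Assume \eqref{J}. The $\fl$-modules below are sums of integrable modules from category $\mathcal O$, so they are completely reducible \cite[Theorem 10.7]{Kac}. For such a module $X$, let $X[\mu]$ be its space of $\fl$-highest vectors of weight $\mu$. The functor $X\mapsto X[\mu]$ is exact.

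In this section, for a $\g$-module $X$, we let $d$ be the differential of $\fu^+$-cohomology on $\bigwedge\fu^-\otimes X$. We let $\partial:\fu^-\otimes X\to X$ be the action map. Both commute with $\fl$. On $X[\mu]$, the terms of \eqref{Casimir} with $e_a\in\fl$ vanish. Hence
\begin{equation}\label{Cas2}
\partial d=q_\nu(\nu-\mu)\quad\text{on }\overline M(\nu)[\mu].
\end{equation}
Filter $\overline M(\nu)=U(\fu^-)\otimes V(\nu)$ by the PBW degree in $\fu^-$. The associated graded $\fu^+$-module is $S(\fu^-)\otimes V(\nu)$. Here $\fu^-$ is the graded dual of $\fu^+$, and $\fu^+$ acts trivially on $V(\nu)$.

\begin{lemma}\label{lift2}
Let $q_\nu(\nu-\mu)=0$. If $y\in(\fu^-\otimes F_k\overline M(\nu))[\mu]$ is killed by $d$ and $\partial$, then $y=du$ for some $u\in F_k\overline M(\nu)[\mu]$.
\end{lemma}

\begin{proof}
The operators $\bar d$ and $\kappa$ of Section \ref{S5} depend only on the Lie algebra $\n^+$. Apply Proposition \ref{vanishing}(b) to the matrices with all entries $-1$. For these, $\n^+$ is free, and every non-zero $\beta\in Q^+$ lies in $\cK$ and has negative norm. So for a free Lie algebra, every $1$-cochain killed by $\bar d$ and $\kappa$ is a coboundary.

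This applies to $\fu^+$, since each multidegree involves only finitely many free generators. It remains true after tensoring with $V(\nu)$ and applying $[\mu]$. Now repeat the induction in the proof of Lemma \ref{lift}, using \eqref{Cas2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
(a) The space in question is the kernel of $d$ on $\overline M(\lambda)[\mu]$. By \eqref{Cas2}, it is zero unless $\mu\preceq\lambda$ and $q_\lambda(\lambda-\mu)=0$. In that case we argue as in the proof of Theorem \ref{A}, with Lemma \ref{lift2} in place of Lemma \ref{lift}. This shows that its associated graded space is $\big(S(\fu^-)^{\fu^+}\otimes V(\lambda)\big)[\mu]$.

The space $S(\fu^-)^{\fu^+}$ is the graded dual of the coinvariants of $S(\fu^+)$. By symmetrization, these coinvariants are $U(\fu^+)/[U(\fu^+),U(\fu^+)]$. So $S(\fu^-)^{\fu^+}$ has the character of $\Cyc(V)$, and the two are isomorphic over $\fl$.

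(b) Grade $\overline M(\lambda)=T(V)\otimes V(\lambda)$ by tensor degree. A submodule $X=\bigoplus_kX_k$ is graded, since the weight determines the degree. The map $V\otimes X_{k-1}\to X_k$ is injective. Hence $X=T(V)\otimes\bigoplus_kY_k$, for any complements $Y_k$ of $VX_{k-1}$ in $X_k$. It suffices to choose each $Y_k$ stable under $\fl$ and killed by $\fu^+$.

Suppose $Y_0,\dots,Y_{k-1}$ have been so chosen, and put $X'=T(V)\otimes\bigoplus_{j<k}Y_j$. This is a direct sum of modules $\overline M(\nu)$ with $q_\lambda(\lambda-\nu)=0$. It contains $X_j$ for $j<k$, and $X'_k=VX_{k-1}$.

Let $u\in X_k[\mu]$. Then $du\in(\fu^-\otimes X')[\mu]$, and $\partial du=q_\lambda(\lambda-\mu)u$. If this scalar is non-zero, then $u\in X'$. If it is zero, then $q_\nu(\nu-\mu)=0$ for each summand of $X'$ with $\nu\succeq\mu$. Lemma \ref{lift2}, applied to each such summand, gives $u'\in X'[\mu]$ with $du'=du$. So $u-u'$ is killed by $\fu^+$.

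By complete reducibility, $X_k=X'_k+X_k^{\fu^+}$. So we can choose $Y_k$ as required.

(c) By (b), the maximal proper submodule of $\overline M(\lambda)$ is $\bigoplus_{\nu\prec\lambda}\overline M(\nu)^{\oplus E_{\lambda\nu}}$ for some numbers $E_{\lambda\nu}$. It contains every maximal vector of weight $\mu\ne\lambda$. So by (a), $n_{\lambda\mu}=\sum_\nu E_{\lambda\nu}n_{\nu\mu}$ for $\mu\neq\lambda$, while $n_{\lambda\lambda}=1$. In terms of triangular matrices this says $(1-E)\,n=1$. Expanding $n^{-1}=\sum_{k\ge0}(-1)^k(n-1)^k$ gives the formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABRR} D. Arnaudon, E. Buffenoir, E. Ragoucy and Ph. Roche, \emph{Universal solutions of quantum dynamical Yang--Baxter equations}, Lett. Math. Phys. 44 (1998).

\bibitem{Bo} R. Borcherds, \emph{Generalized Kac--Moody algebras}, J. Algebra 115 (1988).

\bibitem{FF} B. Feigin and E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

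\bibitem{FGT} S. Fishel, I. Grojnowski and C. Teleman, \emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of Math. 168 (2008).

\bibitem{Fr} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem{GL} H. Garland and J. Lepowsky, \emph{Lie algebra homology and the Macdonald--Kac formulas}, Invent. Math. 34 (1976).

\bibitem{Hu} J. E. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mathcal O$}, Amer. Math. Soc., 2008.

\bibitem{Ju} E. Jurisich, \emph{Generalized Kac--Moody Lie algebras, free Lie algebras and the structure of the Monster Lie algebra}, J. Pure Appl. Algebra 126 (1998).

\bibitem{Kac80} V. G. Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, Invent. Math. 56 (1980).

\bibitem{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

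\bibitem{KK} V. G. Kac and D. A. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979).

\bibitem{KT} M. Kashiwara and T. Tanisaki, \emph{Kazhdan--Lusztig conjecture for symmetrizable Kac--Moody Lie algebras III: positive rational case}, arXiv:math/9812053.

\bibitem{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).

\bibitem{Ko63} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem{Li} H. Li, \emph{Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules}, Contemp. Math. 193 (1996).

\bibitem{MFF} F. G. Malikov, B. L. Feigin and D. B. Fuchs, \emph{Singular vectors in Verma modules over Kac--Moody algebras}, Funct. Anal. Appl. 20 (1986).

\bibitem{Ma} O. Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier 50 (2000).

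\bibitem{Mu} A. Mudrov, \emph{Shapovalov elements of classical and quantum groups}, arXiv:2301.02624.

\bibitem{PST} S. Pal, S. Sarkar and G. K. Teja, \emph{Characters of modules over negative rank-2 Borcherds--Kac--Moody Lie algebras}, arXiv:2606.20386.

\bibitem{PT} S. Pal and G. K. Teja, \emph{Weights and characters of highest weight modules}, arXiv preprint, May 2025.

\bibitem{SV} W. Schmid and K. Vilonen, \emph{Hodge theory and unitary representations of reductive Lie groups}, in: Frontiers of Mathematical Sciences, International Press, 2011.

\bibitem{Sl1} W. Slofstra, \emph{A Brylinski filtration for affine Kac--Moody algebras}, arXiv:1012.2095.

\bibitem{Sl2} W. Slofstra, \emph{Twisted strong Macdonald theorems and adjoint orbits}, arXiv:1105.2971.

\bibitem{Wa} N. R. Wallach, \emph{On the unitarizability of derived functor modules}, Invent. Math. 78 (1984).

\end{thebibliography}

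\end{document}
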